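# String Attractors Are Reachable: $O(\gamma)$-Word Encodings with Random Access

Claude

*Autonomous unpublished manuscript*

**Abstract.** The size $\gamma$ of a smallest string attractor is, up to a constant factor, a lower bound on the sizes of the LZ77 parse, of every grammar and macro scheme, and of the run-length BWT. It has been open whether every string of length $n$ can be stored in $O(\gamma)$ words. We prove that it can. The encoding is computed in randomized polynomial time without knowing an attractor, and it supports random access in $O(n^\varepsilon)$ time. More generally, for every $\tau\ge2$ we obtain $O(\gamma+\gamma\log_\tau(n/\gamma))$ words and $O(\tau\log(2n/\gamma))$ access time.

## 1. Introduction

Let $S$ be a string of length $n$ with $\sigma$ distinct letters from a polynomially bounded integer alphabet. We use the word RAM with $\Theta(\log n)$-bit words.

Belazzougui et al. [1] introduced block trees to support access, rank and select in space close to the size $z$ of the LZ77 parse. Their smallest structure takes $O(z\log(n/z))$ words. Kempa and Prezza [2] isolated the property behind such constructions. An *attractor* is a set of positions such that every substring has an occurrence containing one of them. The minimum size $\gamma$ of an attractor is NP-hard to compute. It satisfies $\gamma=O(\min(z,g,b,r))$, where $g$ and $b$ are the sizes of the smallest grammar and bidirectional macro scheme, and $r$ is the number of BWT runs.

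A central question of the area is whether $\gamma$ is *reachable*, that is, whether $O(\gamma)$ words always suffice to encode $S$, even with no support for queries [3, 4].

### Previous results

- $O(\gamma\log(n/\gamma))$ words suffice, with $O(\log(n/\gamma))$ access time [2].
- The space was refined to $O(\delta\log\frac{n\log\sigma}{\delta\log n})$, where $\delta\le\gamma$ is the substring complexity. This is optimal in terms of $\delta$, so $\delta$ is not reachable [3].
- Copying substrings cannot reach $\gamma$: Thue–Morse words have $\gamma=O(1)$ and $b=\Theta(\log n)$ [7].
- Navarro, Romana and Urbina [5] conjectured that even a larger measure $\chi\geq\gamma$ is unreachable. Shibata and Bannai [6] refuted this in 2026 and record the question for $\gamma$ as still open.
- Duyster and Kociumaka [8] give optimal access times in most regimes above grammar size. Shibata and Fujie [9] give a size–height trade-off for LZ77-type encodings, so we claim no priority for a trade-off stated in terms of $z$ alone. Such encodings have at least $b$ phrases and cannot reach $\gamma$.

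### New results

Logarithms are binary. Put $\Lambda=\log(2n/\gamma)$.

**Theorem 1.** For every $S$ and every $\tau\ge2$ there is a data structure of
$$O\!\left(\gamma+\frac{\gamma\Lambda}{\log\tau}\right)\text{ words}$$
that returns any $S[i]$ in $O(\tau\Lambda)$ worst-case time. Prefix sums of $S$ are supported within the same bounds. With a factor $\sigma$ more space, so are rank and select.

A randomized polynomial-time algorithm builds the structure from $S$ and $\tau$ alone. The structure is always correct, and it meets the bounds with high probability.

**Corollary 2.** Fix $\varepsilon>0$.

1. **$\gamma$ is reachable.** Every string has an encoding of $O(\gamma\log n)$ bits, computable in randomized polynomial time. In this space, access takes $O((n/\gamma)^\varepsilon)$ time.
2. This size is optimal. For $2\le k\le n$, there are $n^{\Theta(k)}$ strings of length $n$ over $k$ letters with $\gamma\le k$.
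3. Access takes $O(\log^{1+\varepsilon}n)$ time in $O(\gamma+\gamma\Lambda/\log\log n)$ words.
4. The suffix array can be stored in $O(r)$ words with $O(n^\varepsilon)$ access time.

Whether $O(z)$ words allow $n^{o(1)}$ access time [8] is not settled here. Theorem 1 gives that time in $O(\alpha\gamma)$ words for any $\alpha=\alpha(n)\to\infty$.

### Approach

We build a grammar with $O(\log n)$ levels and, in expectation, $O(\gamma)$ rules per level. Written with pointers, each rule costs $O(\log n)$ bits. We instead map rules to points in a grid, using lexicographic and colexicographic ranks, and store coordinate differences along a minimum spanning tree.

The analysis charges each expensive tree edge to a drop in the frequency of a substring at an attractor position. The same positions serve all levels, so the charges add up to $O(\log n)$ per position.

The hierarchy combines recompression [10] with return words [11]. The two sorted orders are familiar from Lempel–Ziv indexes [12]. Storing only some levels explicitly is familiar from compressed suffix arrays [13].

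## 2. The hierarchy

Append a new letter $\#$ to $S$, and let $n$ now denote the new length. Let $T$ be the bi-infinite repetition of this string. Let $\Gamma$ be a smallest attractor of the original string together with the position of $\#$. Then $|\Gamma|=\gamma+1$, and every nonempty factor of $T$ has an occurrence containing a point of $\Gamma$. Only the analysis uses $\Gamma$.

For a factor $w$, let $f(w)\in[1,n]$ be its number of occurrences per period. Extending $w$ cannot increase $f(w)$, and $f(w)=1$ if $w$ contains $\#$.

A *level* is a finite nonempty set $\mathcal V$ of nonempty factors, none of which is a factor of another. Its *items* are all occurrences in $T$ of words of $\mathcal V$. No item contains another, so items have the same order by start and by end.

A *link* is the smallest interval containing two consecutive items. Equivalently, it is an interval containing exactly two items, one as a prefix and one as a suffix. Hence **every occurrence of a link word is a link**, and the set $\mathcal E$ of link words is itself a level. Consecutive links intersect exactly in their common item.

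Let $\mathcal V_0$ be the set of letters, and let $\mathcal E_t$ be the set of link words of $\mathcal V_t$. Round $i=0,1,\dots$ has three steps.

- **Join** ($t=3i$). Set $\mathcal V_{t+1}=\mathcal E_t$.
- **Run** ($t=3i+1$). Call a link a *loop* if its two items spell the same word. Let $\mathcal V_{t+1}$ be the set of non-loop link words.
- **Thin** ($t=3i+2$). Give each word of $\mathcal V_{t-1}$ an independent random bit. Each word of $\mathcal V_t$ begins and ends with two different words of $\mathcal V_{t-1}$. Drop it if their bits are $0$ and $1$, in that order. The remaining words form $\mathcal V_{t+1}$.

Thinning drops each item with probability $1/4$. It never drops two consecutive items, because the word of $\mathcal V_{t-1}$ that ends the first also begins the second.

In a run step, consecutive items overlap exactly in the level-$(t-1)$ item that ends the first. So each $V\in\mathcal V_t$ has at most one loop word, which we call $\ell$. We speak of loops only in run steps. Where no $\ell$ exists, nothing counts as a suffix or prefix of $\ell$.

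We stop at the first level $h$ that is divisible by $3$ and has one item per period. In an earlier round, the links of level $3i$ cannot all spell the same word, since $T$ has no period smaller than $n$. So all levels up to $h$ are nonempty. By convention there are no items after level $h$.

The *constituents* of a level-$(t+1)$ link are the level-$t$ links inside it. In a thinning step a link may survive unchanged. Every other level-$(t+1)$ link is a *splice*. Its level-$t$ items are $X,V_1,\dots,V_e,X'$, where $V_1,\dots,V_e$ all spell one word $V$ and form its *core*. The cores are:

- all single items, in a join step;
- all maximal blocks of equal consecutive items, in a run step;
- all dropped items, in a thinning step.

We write a splice word as $W=\langle a,e,c\rangle$, where $a$ and $c$ are its first and last constituent words. Its other $e-1$ constituents spell $\ell$.

Let $\mathcal S(V)$ be the set of splice words of the step with core word $V$, and let $N_V=|\mathcal S(V)|$. Different splices have no core item in common, so
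$$\sum_{W=\langle a,e,c\rangle\in\mathcal S(V)}e\,f(W)\le f(V).\tag{1}$$

Let $\mathcal F_i$ denote the random choices made before round $i$. They determine levels $3i$, $3i+1$ and $3i+2$.

**Lemma 3.**

(a) Every level-$(t+1)$ item begins and ends with a level-$t$ item. For $t<h$, every level-$t$ link lies in a level-$(t+1)$ link.

(b) Given $\mathcal F_i$, a fixed position starts an item of level $3(i+k)$ with probability at most $(3/4)^k$.

(c) For any interval $J$, the links containing $J$ start at the starts of the items containing $J$ and at no more than one other position. So the number of items containing $J$ grows by at most two per round.

(d) $\mathbb E\,h=O(\log n)$ and $\mathbb E\sum_t|\mathcal E_t|=O(\gamma\Lambda)$.

*Proof.* Part (a) is immediate. By (a), start positions can only disappear, and each thinning removes any given one with probability $1/4$. This gives (b).

For (c), number the items in order. Let $\alpha$ be the last one starting no later than $J$, and $\beta$ the first one ending no earlier than $J$. Item $j$ contains $J$ iff $\beta\le j\le\alpha$. The link of items $j$ and $j+1$ contains $J$ iff $\beta-1\le j\le\alpha$.

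For (d), let $q_t(p)$ count the level-$t$ items containing position $p$. Then $q_0=1$ and $\mathbb E q_{3i+3}\le\frac34(\mathbb E q_{3i}+2)$, so $\mathbb E q_t\le8$. The attractor property gives $|\mathcal E_t|\le\sum_{p\in\Gamma}(q_t(p)+1)$. By (b), the expected number of items per period is at most $n(3/4)^{\lfloor t/3\rfloor}$. This bounds $\mathbb Eh$, and it gives
$$\mathbb E|\mathcal E_t|\le\min\{9|\Gamma|,\ n(3/4)^{\lfloor t/3\rfloor}\}.$$
Sum over $t$. ∎

## 3. The code and the data structure

Write *lex* for lexicographic order and *colex* for lexicographic order of reversals. For $W=\langle a,e,c\rangle\in\mathcal S(V)$ define two ranks in $[1,N_V]$:

- $x(W)$ is its rank by colex order of $a$, with ties broken by lex order of $W$;
- $y(W)$ is its rank by lex order of $c$, with ties broken by colex order of $W$.

Identify $W$ with the point $(x(W),y(W),e)$. Give an edge $PQ$ the length $\log(2+\|P-Q\|_1)$. Let $\operatorname{cost}_t(V)$ be the length of a minimum spanning tree on $\mathcal S(V)$ and the origin.

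**Proposition 4.** $\ \mathbb E\sum_{t<h}\sum_{V\in\mathcal V_t}\operatorname{cost}_t(V)=O(\gamma\log n)$.

Sections 4–6 prove this. We first deduce the theorem.

### Proof of Theorem 1

**The grammar.** The *body* of a link runs from the start of its first item to just before the start of its second. The bodies of a level tile $T$, and level-0 bodies are letters. For a splice,
$$\operatorname{body}\langle a,e,c\rangle=\begin{cases}\operatorname{body}(a)\operatorname{body}(\ell)^{e-1}&\text{in a join or run step},\\ \operatorname{body}(a)\operatorname{body}(c)&\text{in a thinning step}.\end{cases}\tag{2}$$
A surviving link keeps its body.

We name each word of $\mathcal V_t$ or $\mathcal E_t$ by its lex rank or its colex rank. A *conversion* computes one rank from the other. Levels are prefix-free, so words beginning with the same level-$t$ item word, or the same level-$t$ link word, are contiguous in lex order. These groups appear in the lex order of that prefix. The mirror statement holds for colex order.

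**What is stored.** Let $d=\lceil\log_8\tau\rceil$.

*Counters.* For each step we list the following in unary, once in lex order and once in colex order.

- For $V\in\mathcal V_t$: the number $N_V$, the number of words of $\mathcal E_t$ beginning with $V$, and whether $V$ is dropped.
- For $u\in\mathcal E_t$: the numbers of words of $\mathcal E_{t+1}$ beginning with $u$ and ending with $u$, the same numbers for splice words only, and whether $u$ is a loop.

This takes $O(|\mathcal E_t|+|\mathcal E_{t+1}|)$ bits.

*Trees.* Root each minimum spanning tree at the origin. Store each point's difference from its parent in binary. List these differences once in $x$-order, with the words $V$ in colex order, and once in $y$-order, with the words $V$ in lex order. This takes $O(\operatorname{cost}_t(V))$ bits per tree.

Also store the absolute coordinates of the points whose depth is in the least populated residue class modulo $d$. Given $V$ and either $x$ or $y$, a walk of at most $d$ edges towards the root recovers all three coordinates.

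*Checkpoints.* Choose the residue class of levels modulo $d$ that minimizes $\sum|\mathcal E_t|$. At those levels and at level 0, store all conversions and body lengths explicitly. At level 0 store the bodies too. Note that $|\mathcal V_t|\le|\mathcal E_t|$ and $|\mathcal E_0|\le2|\Gamma|$.

Concatenate all these bit strings, mark field and list boundaries in parallel bitvectors, and add constant-time rank and select structures of linear size [14]. The total is
$$O\Big(\sum_{t,V}\operatorname{cost}_t(V)+\sum_t|\mathcal E_t|\Big)\text{ bits}\quad+\quad O\Big(\gamma+\frac1d\sum_t|\mathcal E_t|\Big)\text{ words}.\tag{3}$$

**Navigation.** Suppose we have the lex rank of $W\in\mathcal E_{t+1}$. The counters give its first constituent $a$ and its rank among the words beginning with $a$. If $a$ begins no splice, then $W=a$, and converting $a$ gives the colex rank of $W$. Otherwise we proceed as follows.

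1. Convert $a$ to colex. The counters now give $x(W)$ and the colex rank of $V$.
2. Obtain $y(W)$ and $e$ from the tree.
3. Convert $V$ to lex. The counters give the lex ranks of $\ell$ and $c$, and the colex rank of $W$ among the words ending with $c$.
4. Convert $c$ to colex. The counters give the colex rank of $W$.

The reverse conversion is symmetric. The set $\mathcal V_{t+1}$ is a flagged subset of $\mathcal E_t$ or $\mathcal V_t$, so a conversion in it needs one level-$t$ conversion. A body length needs steps 1–3 and, by (2), at most two level-$t$ lengths.

Each operation thus makes at most four calls to the level below and spends $O(d)$ further time. The recursion stops at a checkpoint, so the operation takes $O(d\,4^d)=O(\tau)$ time.

**Queries.** Let $\delta=\max_k d_k/k$, where $d_k$ counts the distinct length-$k$ substrings of the original string. This is computable in polynomial time and satisfies $\delta\le\gamma=O(\delta\log(2n/\delta))$ [3]. Hence $\log(2n/\delta)=O(\Lambda)$.

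Let $t^*$ be the first level with at most $\delta$ links per period. Lemma 3(b) gives $\mathbb E t^*=O(\log(2n/\delta))$. Store the names and start positions of these links, with a table of $O(\delta)$ equally long position buckets. Binary search within a bucket locates the body containing a given position in $O(\Lambda)$ time. We then descend by (2) to level 0, in $O(\tau)$ time per level.

The sum of the letters of a body, or its number of copies of a fixed letter, obeys the same recurrence as its length. Store these values at the checkpoints, and store their prefix sums at level $t^*$. The same descent answers prefix-sum and rank queries. Descending by counts instead of lengths answers select.

**Construction.** By Lemma 3(d), Proposition 4 and Markov's inequality, with probability at least $1/2$ the quantities $h$, $t^*$, $\sum|\mathcal E_t|$ and $\sum\operatorname{cost}$ are all within constant factors of their bounds. Then (3) is the claimed space.

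At most $t+1$ items of level $t$ contain any position, so by periodicity all words have length $O(n(t+1))$. Every construction step therefore takes polynomial time. Repeat the construction $O(\log n)$ times, abandon runs in which $h$ or $t^*$ exceeds its computable bound, and keep the smallest result. If all runs are abandoned, store $S$ uncompressed. ∎

## 4. Splices whose core meets the attractor

A splice word is *central* if, in some occurrence, a core item contains a point of $\Gamma$. For $W=\langle a,e,c\rangle\in\mathcal S(V)$, put
$$\lambda(W)=\log\frac{f(V)}{f(W)}.$$
By (1), $\lambda(W)\ge\log e$.

**Lemma 5.** The central words of $\mathcal S(V)$ can be connected to the origin at cost $O(N_V+\sum_{W\text{ central}}\lambda(W))$.

*Proof.* Group them by $(a,e)$. Within a group, both $x$ and $y$ increase with the lex order of $c$. Connect a group of size $m$ by a path from the origin in this order. By concavity, the path has length at most $m\log(4N_V/m)+\log(1+e)$.

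Let $\theta$ be the sum of $f(W)/f(V)$ over the group. Every $W$ in the group satisfies
$$\log\frac{N_V}m=\log\frac1\theta+\log\frac{\theta N_V}m\le\lambda(W)+\frac{\theta N_V}m.$$
Sum over all central words. By (1), the values $\theta$ of the groups add up to at most 1. ∎

To bound $\sum\lambda(W)$ we must control $q_t(p)$ at a random level $t$. The next lemma makes this possible. It says that any progress the process could make quickly, it is likely to make soon.

**Lemma 6.** Condition on $\mathcal F_i$, with $3i\le h$. Let $I$ be a link of level $3i+s$ in *some* possible continuation. In the random continuation, the expected number of further rounds until $I$ contains no item is $O((s+1)^2)$.

*Proof.* Fix that possible continuation and call its items and links *hypothetical*. Let $G_s$ consist of the word of $I$. For $j<s$, let $G_j$ consist of the hypothetical constituent words of the words in $G_{j+1}$. Then $|G_j|\le3^s$.

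Call a word *clear* if it contains no item of the current actual level. By Lemma 3(a), a clear word stays clear.

Run $2s+1$ phases of $L$ rounds each. A hypothetical item contains an item of level $3i$, so it lies in at most one such item. By Lemma 3(c), throughout these phases it lies in at most $Q=1+2L(2s+1)$ actual items.

We aim to clear $G_0$ in the first phase and each later $G_j$ in two more phases. For each word and each phase, we exhibit at most $2Q$ start positions whose disappearance during the phase suffices. For a word of $G_0$, take the starts of its two items.

Suppose $G_j$ is clear. Fix an occurrence of $W\in G_{j+1}\setminus G_j$. It is a hypothetical splice whose constituents are all clear. Let $V_1,\dots,V_e$ be its core, spanning an interval $J$.

*First clear $J$.* If $e\le2$, then $J$ lies in a constituent and is already clear. Otherwise $J$ has period $\pi$, the distance between the starts of $V_1$ and $V_2$. Any item inside $J$ can be shifted left by a multiple of $\pi$ to an item inside $J$ that starts before $V_2$. So it suffices that the starts of items of this last kind disappear. Such an item does not lie in the clear constituent $V_1\cup V_2$, so it contains $V_2$. There are at most $Q$ of them.

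*Then clear $W$.* An item inside $W$ now lies neither in $J$ nor in the first or last constituent. So it contains $V_1$ or $V_e$. There are at most $2Q$ such items.

By Lemma 3(b), some phase fails with probability at most $(2s+1)\,3^s\,2Q\,(3/4)^L$. For a suitable constant $C$, this is at most $2^{-L/4}$ for all $L\ge C(s+1)$. Summing this tail bound proves the lemma. ∎

**Lemma 7.** Summed over all steps, $\mathbb E\sum_{W\text{ central}}\lambda(W)=O(\gamma\log n)$.

*Proof.* Fix $p\in\Gamma$ and $K\ge1$. Call an interval *rare* if its word has $f\le K$, and *frequent* otherwise. Let $Y$ count the pairs $(t,X)$ such that $X$ is a frequent level-$t$ item containing $p$ and some rare level-$(t+1)$ link contains $p$. We will show that $\mathbb EY=O(1)$.

This suffices. Indeed, $\lambda(W)$ is at most one plus the number of $K\in\{1,2,4,\dots\}$ with $f(W)\le K<f(V)$. For central $W$, each such $K$ yields a pair $(t,X)$ for some $p\in\Gamma$, where $X$ is a core item of $W$. The pair determines $W$. There are $O(\gamma\log n)$ choices of $(p,K)$, and Lemma 3(d) covers the additive ones.

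Let $\rho$ be the least $i$ such that a rare link of level $3i$ contains $p$. It exists because every link of level $h$ contains $\#$. By Lemma 3(a), once a rare link contains $p$, one does at every later level. Thus only levels $t\ge3\rho-3$ contribute to $Y$.

Let $q^*=q_{3\rho-3}(p)$, or $q^*=1$ if $\rho=0$. Each of the levels $3\rho-3,\dots,3\rho$ has at most $q^*+2$ items containing $p$.

*Levels $t\ge3\rho$.* Let $Z_t$ count the frequent items containing $p$. Let $X_1,\dots,X_q$ be all the items containing $p$, with neighbours $X_0$ and $X_{q+1}$. The links containing $p$ are $A_0,\dots,A_q$, where $A_j$ joins $X_j$ to $X_{j+1}$. Some $A_s$ is rare.

Map a frequent $A_j$ to $X_{j+1}$ if $j<s$, and to $X_j$ if $j>s$. This is an injection into the frequent items containing $p$. So join and run steps do not increase $Z_t$. Thinning multiplies it by $3/4$ in expectation. Since $\rho$ is a stopping time,
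$$\mathbb E\sum_{t\ge3\rho}Z_t\le12\,\mathbb E(q^*+2).$$
It remains to show that $\mathbb Eq^*=O(1)$.

*Bounding $q^*$.* For $k\ge1$, let $\rho_k$ be the least $i$ with $\Pr(\rho\le i+k+1\mid\mathcal F_i)>0$. This is a stopping time, and $\rho_k\le\rho$. At time $\rho_k$, some continuation produces a rare link $I\ni p$ within $k+1$ rounds. At any level, an interval that contains no item lies inside a link, and a link containing $I$ is rare. Lemma 6 therefore gives
$$\mathbb E(\rho-\rho_k)=O(k^2).$$

By Lemma 3(c), round $i$ adds at most two positions to the set of starts of items containing $p$. These positions are determined by $\mathcal F_i$. Apart from $p$ itself, every start counted by $q^*$ was added in some round $i$ and then survived $k\ge1$ thinnings, where $\rho=i+k+1$. This equality implies $\rho_k\le i<\rho$, an event determined by $\mathcal F_i$. By Lemma 3(b),
$$\mathbb Eq^*\le1+\sum_{k\ge1}\sum_i2\left(\tfrac34\right)^k\Pr(\rho_k\le i<\rho)=1+\sum_{k\ge1}2\left(\tfrac34\right)^k\mathbb E(\rho-\rho_k)=O(1).\qquad∎$$

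## 5. The other splices

This section holds for every outcome of the random choices. It uses only the structure of levels and splices. That structure is symmetric under reversal, which exchanges $a$ with $c$, lex with colex, and $x$ with $y$.

### 5.1 Weights and arms

Define weights on link words from the top level down. Put $\omega_h=1$ and
$$\omega_t(u)=1+\frac16\sum_{\substack{W\in\mathcal E_{t+1}\\u\text{ is a constituent word of }W}}\omega_{t+1}(W).\tag{4}$$
Let $M_t$ be the total weight of $\mathcal E_t$. A link has at most three constituent words, so $M_t\le|\mathcal E_t|+M_{t+1}/2$. Hence
$$M_t\le2n,\qquad\sum_tM_t\le2\sum_t|\mathcal E_t|.\tag{5}$$
Let $F_t(w)$ be the total weight of the words of $\mathcal E_t$ that end with $w$.

The *right arm* of $p\in\Gamma$ is the sequence of words $w_0,\dots,w_h$, where $w_t$ runs from position $p+1$ to the end of the first level-$t$ item that starts after $p$. The word $w_t$ contains exactly one level-$t$ item and is a prefix of $w_{t+1}$. The link entering that item ends with $w_t$, so $F_t(w_t)\ge1$.

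Left arms are the mirror image. There are $2|\Gamma|$ arms in all.

**Lemma 8.** If $W\in\mathcal E_{t+1}$ ends with $w_{t+1}$, then one of its constituents ends with $w_t$. Consequently $F_{t+1}(w_{t+1})\le6F_t(w_t)$.

*Proof.* The suffix $w_{t+1}$ of $W$ is proper, because it contains only one level-$(t+1)$ item. Its prefix $w_t$ therefore ends with a level-$t$ item that is not the first one in $W$. The preceding item lies in $W$. It starts before this copy of $w_t$, since $w_t$ contains only one item. The link joining these two items is the required constituent. The inequality follows from (4). ∎

For an arm define
$$\Delta_t=\log\frac{6F_t(w_t)}{F_{t+1}(w_{t+1})}+\log\frac{f(w_t)}{f(w_{t+1})},\qquad D_t=\Delta_{t-1}+\Delta_t,$$
with $\Delta_{-1}=0$. Both terms of $\Delta_t$ are nonnegative, and they telescope. So for every arm,
$$\sum_{t<h}D_t=O(h+\log n).\tag{6}$$

### 5.2 Classes of nearby splices

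Fix a step $t$, a core word $V$ and a threshold $K\ge1$. A *row* is a word $a\in\mathcal E_t$ that ends with $V$ and differs from $\ell$. Its *stem* $u(a)$ is its shortest suffix $u$ such that
$$|u|\ge|V|,\qquad u\text{ is not a suffix of }\ell,\qquad F_t(u)\le K.$$
If there is no such suffix, put $u(a)=a$.

Every link word ending with $u(a)$ is a row with the same stem. So the rows with a given stem form a colex interval, which we call a *cell*. A cell either has weight at most $K$ or is a single row.

Lay out all link words ending with $V$, including $\ell$, as adjacent segments on a line. Use colex order, and give each segment a length equal to its weight. Partition the rows into *parts* as follows.

- A cell of weight greater than $K$ is a *heavy* part by itself.
- Two other cells belong to the same *light* part if their left endpoints lie in the same interval $[iK,(i+1)K)$ and they are not on opposite sides of $\ell$.

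A light part lies within a segment of length $2K$. Also, for every $w$ ending with $V$,
$$\text{the rows ending with }w\text{ meet }O(1+F_t(w)/K)\text{ parts}.\tag{7}$$

Define *columns* (link words other than $\ell$ that begin with $V$), their stems and their parts symmetrically. Two words of $\mathcal S(V)$ are in the same *$K$-class* if they have the same row part, the same column part and the same $e$.

**Lemma 9.** Two points in the same $K$-class have $\|P-Q\|_1\le24K$.

*Proof.* By symmetry, it suffices to show that their $x$-coordinates differ by at most $12K$.

If the row part is light, all splice words between the two in $x$-order have their rows in a set of weight at most $2K$. By (4), a row $a$ begins at most $6\omega_t(a)$ splice words. This gives the bound.

If the row part is heavy, the two words are $\langle a,e,c\rangle$ and $\langle a,e,c'\rangle$. We may assume $c\ne c'$, so their column part is light. A splice word between them in $x$-order is also between them in lex order. It therefore shares their prefix through $V_e$, and its link leaving $V_e$ spells a word $c''$ between $c$ and $c'$. Thus $c''\ne\ell$, and the splice word is $\langle a,e,c''\rangle$. There are at most $2K$ choices of $c''$, since all weights are at least 1. ∎

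**Lemma 10.** Every $K$-class without a central word has a *witness* arm, as follows. Up to reversal, the witness is the right arm of some $p\in\Gamma$, and the class contains a word $W=\langle a,e,c\rangle$ with an occurrence in which $w_t$ ends at the end of $V_1$ and $w_{t+1}$ ends at the end of $W$. The row $a$ ends with $w_t$, and one of the following holds:

(i) $w_t$ is not a suffix of $\ell$, and $F_t(w_t)>K$;

(ii) $w_t$ is a suffix of $\ell$, $\ e\le2^{D_t}$, and $F_t(V)\le2^{D_t}\omega_t(c)$.

For fixed $t$ and $K$, an arm witnesses at most one class over all $V$.

*Proof.* Take any word in the class and trim it to run from the start of its row stem $u$ to the end of its column stem. The trimmed word has an occurrence containing some $p\in\Gamma$. That occurrence contains consecutive items $V_1,\dots,V_e$ spelling $V$.

The link entering $V_1$ ends with $u$, because either $u$ is a whole link or $V_1$ is the only item in $u$. So that link is a row with stem $u$, and in particular it is not a loop. The same holds on the right. Hence $V_1,\dots,V_e$ is the core of a splice $W$ in the same class.

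The core items cover their span, and $W$ is not central. So $p$ lies outside that span, say before $V_1$. Then $V_1$ is the first level-$t$ item starting after $p$, and $w_t$ is a proper suffix of $u$. The first level-$(t+1)$ item of $W$ starts at or before $p$, and the second starts after $p$. So $w_{t+1}$ ends where $W$ ends. In particular, the arm and $t$ determine $W$.

If $w_t$ is not a suffix of $\ell$, the definition of the stem gives $F_t(w_t)>K$. This is case (i).

Suppose instead that $w_t$ is a suffix of $\ell$. Every occurrence of $w_{t+1}$ contains the last $e$ items of a maximal block of copies of $V$, and each of these items ends an occurrence of $w_t$. Different occurrences of $w_{t+1}$ use different blocks. Thus $f(w_t)\ge e\,f(w_{t+1})$, which gives $e\le2^{D_t}$.

Since $\ell$ exists, step $t-1$ is a join. So $V$ is the only constituent word of $\ell$, and it is a constituent word of every level-$t$ link ending with $V$. Lemma 8, applied to $\ell$, shows that $V$ ends with $w_{t-1}$. Also, $w_{t+1}$ ends with $c$. Using (4) twice,
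$$F_t(V)\le6\omega_{t-1}(V)\le6F_{t-1}(w_{t-1})\le\tfrac16\,2^{D_t}F_{t+1}(w_{t+1})\le2^{D_t}\omega_t(c).\qquad∎$$

**Lemma 11.** Let $K=2^j$. Over all $V\in\mathcal V_t$ with $N_V>6K$, the number of $K$-classes without a central word is at most
$$\#\{\text{arms with }D_t>j/4\}+O\big((M_t+M_{t+1})K^{-1/2}\big).$$

*Proof.* The first term covers classes whose witness has $D_t>j/4$. By symmetry, it remains to count the classes witnessed by right arms with $2^{D_t}\le K^{1/4}$.

*Type (i).* Consider two such witnesses, and suppose $w'_{t+1}$ is a suffix of $w_{t+1}$. The two words end with the same level-$t$ link, so $c'=c$ and $V'=V$. Counting level-$t$ items gives $e'\le e$. If $e'<e$, then $w'_t$ ends with a core item other than $V_1$ and does not contain the preceding one. This makes $w'_t$ a suffix of $\ell$, contrary to (i). So $e'=e$, and $w'_t$ is a suffix of $w_t$.

Let $\mathcal U$ be the set of suffix-minimal words among the words $w_{t+1}$ of these witnesses. Each class in question is then determined by two things: a word $w'_{t+1}\in\mathcal U$, which fixes $V$, $e$ and $c$, and a part containing a row that ends with $w'_t$. By (7) and (i), the number of such parts is
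$$O(F_t(w'_t)/K)=O\big(K^{-3/4}F_{t+1}(w'_{t+1})\big).$$
No link word ends with two different words of $\mathcal U$. The total is therefore $O(K^{-3/4}M_{t+1})$.

*Type (ii).* Fix a column $c$ used by such a witness. It determines $V$ and the column part. There are at most $K^{1/4}$ choices of $e$. By (4), $F_t(V)\ge N_V/6>K$. So by (7) and (ii), there are $O(F_t(V)/K)=O(K^{-3/4}\omega_t(c))$ row parts. Summing over $c$ gives $O(K^{-1/2}M_t)$. ∎

## 6. Proof of Proposition 4

Fix a step $t$, and put
$$B_t=\sum_{W\text{ central in step }t}\lambda(W)+\sum_{\text{arms}}D_t.$$

**Exponents.** Apply Lemma 10 with $K=M_t$, for which case (i) is impossible. Every pair $(V,e)$ that occurs in the step then has either a central word with $\lambda\ge\log e$ or a witness arm with $D_t\ge\log e$. Different pairs use different words and arms. Therefore
$$\sum_{\text{distinct }(V,e)}\log e\le B_t.\tag{8}$$

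**The tree for $V$.** Connect the central words to the origin by Lemma 5.

Call $j\in\{1,2,4,8,\dots\}$ *active* if $N_V>6\cdot2^j$. For every active $j$, choose a representative of each $2^j$-class, taking a central word whenever the class has one. For a non-central $W$, let $j(W)$ be the largest active $j$ at which $W$ is a representative, or $1/2$ if there is none.

- If $2j(W)$ is active, attach $W$ to the representative of its $2^{2j(W)}$-class. That representative is central or has a larger value of $j(\cdot)$, so no cycle arises. By Lemma 9, the edge has length $O(j(W))$.
- Otherwise $N_V\le6\cdot2^{2j(W)}$, and we call $W$ *leftover*. For each $e$, attach one leftover word with exponent $e$ to the origin, at cost $O(j(W)+\log e)$. Attach every other leftover word $W'$ with that exponent to it, at cost $O(j(W'))$.

These edges form a spanning tree.

**Total length.** A non-central representative belongs to a class without a central word. Summing over all $V$ and using Lemma 11,
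$$\sum_{W\text{ non-central}}j(W)\le|\mathcal E_{t+1}|+\sum_{j\in\{1,2,4,\dots\}}j\Big(\#\{\text{arms with }D_t>j/4\}+O\big((M_t+M_{t+1})2^{-j/2}\big)\Big).$$
Since $j$ ranges over powers of two, an arm contributes at most $8D_t$. The series $\sum_j j2^{-j/2}$ converges. Together with Lemma 5 and (8), this gives
$$\sum_V\operatorname{cost}_t(V)=O(M_t+M_{t+1}+B_t).$$

Now sum over $t$ and take expectations.

- The terms $M_t$ contribute $O(\gamma\Lambda)$, by (5) and Lemma 3(d).
- The central words contribute $O(\gamma\log n)$, by Lemma 7.
- The $2|\Gamma|$ arms contribute $O(\gamma\log n)$, by (6) and Lemma 3(d).

This proves Proposition 4 and completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 2

**Part 1.** Take $\tau=n$ in Theorem 1 for the encoding. Take $\tau=2(n/\gamma)^{\varepsilon/2}$ for the access bound.

**Part 2.** Part 1 gives the upper bound. For the lower bound, place the letters $1,\dots,k-1$ at distinct positions and fill the other positions with $0$. Those $k-1$ positions, together with the first position of a longest run of zeros, form an attractor. The number of such strings is
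$$n(n-1)\cdots(n-k+2)\ge(n!)^{(k-1)/n}\ge n^{(k-1)/2}.$$

**Part 3.** Take $\tau=2\log^\varepsilon n$.

**Part 4.** Following [15], consider the differential suffix array, given by $A[1]=\mathrm{SA}[1]$ and $A[i]=\mathrm{SA}[i]-\mathrm{SA}[i-1]$. If $i$ does not start a BWT run, then $\mathrm{LF}(i-1)=\mathrm{LF}(i)-1$ and $A[\mathrm{LF}(i)]=A[i]$. So LF maps any interval of $A$ containing no run start to an interval with the same content. Since LF is a single cycle, iterating it eventually yields an interval containing a run start. The $r$ run starts are therefore an attractor of $A$. Apply Theorem 1 to $A$ with $\tau=2n^{\varepsilon/2}$, and compute $\mathrm{SA}[i]$ as a prefix sum. ∎
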